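\documentclass[a4paper, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsfonts}
\usepackage[margin=2.25cm]{geometry}
\usepackage{hyperref}

\title{The Cowling-Haagerup constant of a free product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum groups, weak amenability, free products, completely bounded maps}
\subjclass[2020]{20G42, 46L09, 46L07, 43A22}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmetoile}{Theorem}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ir}{Irr}
\DeclareMathOperator{\Pol}{Pol}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
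\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\Delta}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\widehat}
\newcommand{\w}{\omega}

\begin{document}

\begin{abstract}
We prove that the Cowling-Haagerup constant of a free product of discrete quantum groups, amalgamated over a finite quantum subgroup, is the supremum of the constants of the factors. In particular, a free product of two weakly amenable discrete groups is weakly amenable. The same formula holds for graphs of quantum groups with finite edge groups, and for free products of von Neumann algebras amalgamated over a finite-dimensional subalgebra.
\end{abstract}

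\maketitle

\section{Introduction}

A discrete group is \emph{weakly amenable} if the constant function $1$ is a pointwise limit of finitely supported multipliers with uniformly bounded completely bounded norms. The best bound $\Lambda_{cb}$ is a fine invariant: M. Cowling and U. Haagerup showed in \cite{CH} that it equals $2n-1$ for lattices in $Sp(n, 1)$. The definition was carried over to Kac algebras by J. Kraus and Z.-J. Ruan \cite{KR} and makes sense for all discrete quantum groups. The behaviour of $\Lambda_{cb}$ under subgroups, increasing unions and direct products is understood in that generality (see \cite{F15} and \cite{K}). For free products, even the finiteness of $\Lambda_{cb}(G_{1}\ast G_{2})$ for two weakly amenable groups has remained open \cite[Question 6.15]{V24}.

Most of what is known concerns the value $1$. M. Bo\.{z}ejko and M.A. Picardello \cite{BP} treated amenable factors, and E. Ricard and Q. Xu \cite{RX} proved that groups with $\Lambda_{cb} = 1$ are closed under free products. A. Freslon extended this to quantum groups in \cite{F12}, and then allowed amalgamation in \cite[Thm 3.18]{F15}, which is our starting point.

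\begin{thmetoile}[Freslon]
A free product of discrete quantum groups with $\Lambda_{cb} = 1$, amalgamated over a finite quantum subgroup, has $\Lambda_{cb} = 1$.
\end{thmetoile}

The proofs in \cite{RX}, \cite{F12} and \cite{F15} use that a unital multiplier of norm close to $1$ is close to a completely positive map. The extensions to graph products by E. Reckwerdt \cite{R} and M. Borst \cite{Bo} are also confined to the value $1$. Beyond it, I. Vergara \cite{V22} proved that the free product of an amenable group and a hyperbolic group is weakly amenable, without a value for the constant. We remove the restriction altogether.

\begin{thmetoile}
For any family $(\h{\G}_{i})_{i\in I}$ of discrete quantum groups with a common finite quantum subgroup $\h{\HH}$,
\begin{equation*}
\Lambda_{cb}(\ast_{\h{\HH}}\h{\G}_{i}) = \sup_{i}\Lambda_{cb}(\h{\G}_{i}).
\end{equation*}
For any family $(M_{i})_{i\in I}$ of von Neumann algebras with faithful normal conditional expectations onto a common finite-dimensional subalgebra $B$,
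\begin{equation*}
\Lambda_{cb}(\ast_{B}M_{i}) = \sup_{i}\Lambda_{cb}(M_{i}).
\end{equation*}
\end{thmetoile}

No unimodularity is assumed. The second formula was proved in \cite{RX} for $B = \C$ and injective $M_{i}$. To our knowledge it is new even when $B = \C$ and all the constants are equal to $1$, which is the von Neumann algebraic form, for faithful states, of the problem motivating \cite{RX}.

The idea is easily described for groups. We look for hermitian functions $\phi$, equal to $1$ at the neutral element, such that
\begin{equation*}
\phi(g^{-1}g') - \phi(g^{-1})\phi(g') = \langle \xi(g'), \eta(g)\rangle \quad\text{with}\quad \|\xi(g)\|^{2}, \|\eta(g)\|^{2}\leqslant C(1 - \vert\phi(g)\vert^{2}).
\end{equation*}
A free product of such functions has completely bounded norm at most $C$, because the contributions of the letters of a word form a telescoping sum. The main point is that this stronger form of weak amenability comes for free: it holds for the average of many multipliers living at widely separated scales, with an arbitrarily small loss in the constant.

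The paper is organized as follows. Section \ref{sec:preliminaries} fixes notations and states the standard facts we rely on. In Section \ref{sec:maps} we give the operator algebraic version of the condition above, prove the free product estimate and carry out the averaging. Section \ref{sec:permanence} contains the proofs of the two formulas, followed by applications to HNN extensions and graphs of quantum groups.

\section{Preliminaries}\label{sec:preliminaries}

All representations and inclusions of algebras are unital. A linear map $T$ is \emph{hermitian} if $T(x^{*}) = T(x)^{*}$.

\subsection{Completely bounded maps}

Let $M$ be a von Neumann algebra. Every normal completely bounded map $\Phi : M\to \B(H_{0}, H)$ can be written $\Phi(x) = V^{*}\pi(x)W$, with $\pi$ a normal representation and $\|V\|^{2}, \|W\|^{2}\leqslant\|\Phi\|_{cb}$ (take the normal part of the representation in \cite[Thm 8.4]{P}). Taking direct sums gives the following.

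\begin{lem}\label{lem:sum}
Let $\Phi_{1}, \dots, \Phi_{n} : M\to\B(H)$ be normal maps with $\|\Phi_{j}\|_{cb}\leqslant C$ and let $X_{j}\in \B(H)$. Then $\sum_{j}X_{j}^{*}\Phi_{j}(x)X_{j} = V^{*}\pi(x)W$, where $\pi$ is a normal representation and both $V^{*}V$ and $W^{*}W$ are dominated by $C\sum_{j}X_{j}^{*}X_{j}$.
\end{lem}

Assume that $M$ has a cyclic and separating vector $\Omega$. For a linear map $T$ from a weakly dense $*$-subalgebra of $M$ to $M$, we write $T^{(2)}$ for the operator $x\Omega\mapsto T(x)\Omega$. The functionals $\langle\,\cdot\,\Omega, \xi\rangle$ are norm dense in $M_{*}$. Together with Kaplansky's density theorem, this has two consequences which will be used freely.
\begin{itemize}
\item If $T$ is completely bounded and $T^{(2)}$ is bounded, then $T$ extends to a normal map on $M$ with the same completely bounded norm.
\item If $(T_{t})$ is a bounded net of maps on $M$ and $T_{t}^{(2)}\to 1$ strongly, then $T_{t}\to\Id$ in the point-weak-$*$ topology.
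\end{itemize}

\subsection{Amalgamated free products}

Throughout, $B$ is a finite-dimensional C*-algebra with a faithful tracial state $\tau$. We fix a finite group $\U$ of unitaries which spans $B$, for instance the block diagonal signed permutation matrices.

A \emph{pair} $(M, \E)$ is a von Neumann algebra containing $B$, with a faithful normal conditional expectation $\E : M\to B$. We set $\varphi = \tau\circ\E$ and denote its GNS construction by $(H, \Omega)$. The formula $(x\Omega)b = xb\Omega$ makes $H$ a Hilbert $M$-$B$-bimodule. The projection $e$ onto $B\Omega = L^{2}(B)$ has finite rank, commutes with both actions of $B$, and satisfies $exe = \E(x)e$. We set $M^{\circ} = \ker\E$ and $H^{\circ} = (1-e)H$.

Tensor products of Hilbert $B$-bimodules are always taken over $B$. The tensor product of bimodule maps respects composition and adjoints, hence positivity. Given pairs $(M_{i}, \E_{i})_{i\in I}$, set
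\begin{equation*}
\F = L^{2}(B)\oplus\bigoplus_{n\geqslant 1}\ \bigoplus_{i_{1}\neq i_{2}\neq\dots\neq i_{n}}H_{i_{1}}^{\circ}\otimes\dots\otimes H_{i_{n}}^{\circ}
\end{equation*}
and let $\F_{i}$ be the sum of $L^{2}(B)$ and of the summands with $i_{1}\neq i$. Then $M_{i}$ acts on $\F = H_{i}\otimes\F_{i}$, and these actions generate the von Neumann algebra $\ast_{B}M_{i}$ (see e.g. \cite{U}). The vector $\Omega\in L^{2}(B)$ is cyclic and separating.

A \emph{reduced word} is a product $a_{1}\cdots a_{n}$ with $a_{j}\in M_{i_{j}}^{\circ}$ and $i_{j}\neq i_{j+1}$. Together with $B$, reduced words span a weakly dense $*$-subalgebra $\A$, which is the algebraic amalgamated free product. Compression to $H_{i}\subset\F$ gives a normal conditional expectation $\E_{M_{i}}$ onto $M_{i}$. It vanishes on all reduced words except those with $n = 1$ and $i_{1} = i$.

\subsection{Discrete quantum groups}

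We follow the conventions of \cite{F15}. A discrete quantum group $\h{\G}$ is determined by the Hopf $*$-algebra $(\Pol(\G), \D, \varepsilon_{\G})$ spanned by the coefficients of the irreducible unitary representations $u^{\alpha}$, $\alpha\in\Ir(\G)$, of its compact dual. The Haar state $h$ is faithful on $L^{\infty}(\G)$. The coefficient spaces of the $u^{\alpha}$ are finite-dimensional and mutually orthogonal for $h$.

A quantum subgroup $\h{\HH}$ is given by a Hopf $*$-subalgebra $\Pol(\HH)$. By \cite[Prop 2.2]{Ve}, there is an $h$-preserving conditional expectation $\E$ onto $L^{\infty}(\HH)$. Its kernel in $\Pol(\G)$ is the span $\Pol(\G)^{\circ}$ of the coefficients of the $u^{\alpha}$ with $\alpha\notin\Ir(\HH)$, so that
\begin{equation}\label{eq:coalgebra}
\D(\Pol(\G)^{\circ})\subset\Pol(\G)^{\circ}\otimes\Pol(\G)^{\circ}.
\end{equation}
We call $\h{\HH}$ \emph{finite} if $B = \Pol(\HH)$ is finite-dimensional. Its Haar state $\tau$ is then a trace and $(L^{\infty}(\G), \E)$ is a pair with $\varphi = h$. If $\h{\G} = \ast_{\h{\HH}}\h{\G}_{i}$, then $\Pol(\G)$ is the algebraic free product of the $\Pol(\G_{i})$ over $B$ and $L^{\infty}(\G) = \ast_{B}L^{\infty}(\G_{i})$ (see \cite{Wa} and \cite{Ve}).

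\subsection{Approximation properties}

The \emph{multiplier} associated with a linear functional $\w$ on $\Pol(\G)$ is $m_{\w} = (\w\otimes\Id)\circ\D$. It is the map $m_{a}$ of \cite{F15}, where $a$ has components $(\w\otimes\Id)(u^{\alpha})$. Applying the counit shows that a linear map $T$ on $\Pol(\G)$ is a multiplier if and only if
\begin{equation}\label{eq:multiplier}
\D\circ T = (T\otimes\Id)\circ\D.
\end{equation}
A multiplier preserves each coefficient space, so that finite support means finite rank. Norms on $\Pol(\G)$ are those of $L^{\infty}(\G)$.

\begin{de}
The constant $\Lambda_{cb}(\h{\G})\in[1, \infty]$ is the infimum of the numbers $C$ such that the identity of $\Pol(\G)$ is a pointwise limit of finite-rank multipliers of completely bounded norm at most $C$. If it is finite, $\h{\G}$ is \emph{weakly amenable}. For a von Neumann algebra $M$, the constant $\Lambda_{cb}(M)$ is defined in the same way, using normal finite-rank maps and the point-weak-$*$ topology.
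\end{de}

By \cite[Prop 3.1 and Prop 3.6]{F15}, $\Lambda_{cb}$ does not increase when passing to a quantum subgroup, and the constant of an increasing union of quantum subgroups is the supremum of their constants.

\section{Free products of completely bounded maps}\label{sec:maps}

We first single out a class of maps whose free products are completely bounded. We then show that convex combinations are enough to produce such maps.

\subsection{Dilatable maps}

Let $(M, \E)$ be a pair. A map $T : M\to M$ is called \emph{regular} if it is normal, completely bounded, unital and $B$-bimodular, satisfies $\E\circ T = \E$, and $T^{(2)}$ is bounded. In that case $R = T^{(2)}$ is a $B$-bimodule map and $Re = eR = e$.

\begin{de}\label{de:dilatable}
Let $C\geqslant 1$. A regular map $T$, with $R = T^{(2)}$, is \emph{$C$-dilatable} if there are a $B$-bimodule map $S\in\B(H)$ with $Se = eS = e$, a normal representation $\pi : M\to\B(K)$ and operators $V, W : H\to K$ such that
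\begin{equation}\label{eq:dilatable}
T(x) = RxS^{*} + V^{*}\pi(x)W, \qquad V^{*}V\leqslant C(1 - RR^{*}), \qquad W^{*}W\leqslant C(1 - SS^{*}).
\end{equation}
\end{de}

The inequalities force $R$ and $S$ to be contractions and give $Ve = We = 0$.

\begin{ex}\label{ex:radial}
For $w\in\C$ with $\vert w\vert < 1$, let $T = \E + w(\Id - \E)$. Then $R = e + w(1-e)$ and
\begin{equation*}
T(x) - RxR = (1-w)(1-e)(wx + \E(x))(1-e).
\end{equation*}
Since $1 - RR^{*} = (1 - \vert w\vert^{2})(1-e)$, Lemma \ref{lem:sum} shows that $T$ is $C$-dilatable, with $S = R^{*}$ and $C = \vert 1-w\vert/(1 - \vert w\vert)$. In particular, $\E$ is $1$-dilatable.
\end{ex}

In order to take tensor products over $B$, we need $V$ and $W$ to be bimodule maps.

\begin{lem}\label{lem:bimodule}
In Definition \ref{de:dilatable}, we can assume that $K$ is a Hilbert $M$-$B$-bimodule and that $V$ and $W$ are $B$-bimodule maps.
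\end{lem}

\begin{proof}
The map $x\mapsto T(x) - RxS^{*}$ is $B$-bimodular and its values commute with the right action of $B$. Moreover, $RR^{*}$ and $SS^{*}$ commute with both actions. Replace $W$ by $\vert\U\vert^{-1}\sum_{u\in\U}\pi(u)^{*}Wu$, and similarly for $V$. The equality in \eqref{eq:dilatable} is preserved by bimodularity, and the inequalities by convexity of $\xi\mapsto\|\xi\|^{2}$. The new operators are left $B$-linear.

Now let $\widetilde{K}$ be the space of linear maps $f : B\to K$, with $\|f\|^{2} = \vert\U\vert^{-1}\sum_{u\in\U}\|f(u)\|^{2}$, and set $(xfb)(b') = \pi(x)f(bb')$. Elements of $\U$ act unitarily on the right, so that $\widetilde{K}$ is a Hilbert $M$-$B$-bimodule. The operators given by $(\widetilde{W}\xi)(b) = W(\xi b)$ and $(\widetilde{V}\xi)(b) = V(\xi b)$ are bimodule maps. They satisfy \eqref{eq:dilatable} by the commutation with the right action noted above.
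\end{proof}

The following construction is modelled on the one used by E. Blanchard and K. Dykema \cite{BD} for completely positive maps. The inequalities in \eqref{eq:dilatable} replace the isometry of the Stinespring operators.

\begin{prop}\label{prop:freeproduct}
Let $(M_{i}, \E_{i})_{i\in I}$ be pairs and let $T_{i}$ be a $C$-dilatable map on $M_{i}$ for each $i$. Then there is a normal map $\ast_{i}T_{i}$ on $M = \ast_{B}M_{i}$ with $\|{\ast_{i}T_{i}}\|_{cb}\leqslant C$, which is the identity on $B$ and sends each reduced word $a_{1}\cdots a_{n}$ to $T_{i_{1}}(a_{1})\cdots T_{i_{n}}(a_{n})$.
\end{prop}

\begin{proof}
Take $R_{i}, S_{i}, \pi_{i}, K_{i}, V_{i}, W_{i}$ as in Lemma \ref{lem:bimodule}.

\emph{Step 1: the representation.} Let $\KK\supset\F$ be the direct sum of $L^{2}(B)$ and of all the spaces $L_{1}\otimes\dots\otimes L_{n}$, where $i_{1}\neq\dots\neq i_{n}$, each $L_{j}$ is either $H_{i_{j}}^{\circ}$ or $K_{i_{j}}$, and the second choice is made at most once. Let $\KK_{i}$ be the sum of $L^{2}(B)$ and of the summands with $i_{1}\neq i$. Then
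\begin{equation*}
\KK = (H_{i}\otimes\KK_{i})\oplus(K_{i}\otimes\F_{i}),
\end{equation*}
and we let $a\in M_{i}$ act by $(a\otimes 1)\oplus(\pi_{i}(a)\otimes 1)$. These actions agree on $B$, hence define a $*$-representation $\sigma$ of $\A$.

Let $\zeta\in K_{i}\otimes\F_{i}$. A reduced word which is not in $M_{i}$ sends $\zeta$ into summands whose first factor is some $H_{j}^{\circ}$. Therefore
\begin{equation*}
\langle\sigma(x)\zeta, \zeta\rangle = \langle(\pi_{i}(\E_{M_{i}}(x))\otimes 1)\zeta, \zeta\rangle
\end{equation*}
for all $x\in\A$. The right-hand side is a normal positive functional on $M$, so the cyclic subrepresentation generated by $\zeta$ extends to a normal representation of $M$. The same is true of the subrepresentation $\F$. These subrepresentations span a dense subspace of $\KK$. By polar decomposition and Zorn's lemma, $\sigma$ is equivalent to a direct sum of subrepresentations of them. Thus $\sigma$ extends to a normal representation of $M$.

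\emph{Step 2: the operators.} Define $\W : \F\to\KK$ to be the identity on $L^{2}(B)$ and, on $H_{i_{1}}^{\circ}\otimes\dots\otimes H_{i_{n}}^{\circ}$,
\begin{equation*}
\W = S_{i_{1}}^{*}\otimes\dots\otimes S_{i_{n}}^{*} + \sum_{j=1}^{n}S_{i_{1}}^{*}\otimes\dots\otimes S_{i_{j-1}}^{*}\otimes W_{i_{j}}\otimes 1\otimes\dots\otimes 1.
\end{equation*}
All these terms, for all sequences of indices, take their values in different summands of $\KK$. Set $D_{0} = 1$ and $D_{j} = S_{i_{1}}S_{i_{1}}^{*}\otimes\dots\otimes S_{i_{j}}S_{i_{j}}^{*}\otimes 1\otimes\dots\otimes 1$. By \eqref{eq:dilatable}, we have on the above summand
\begin{equation*}
\W^{*}\W\leqslant D_{n} + C\sum_{j=1}^{n}(D_{j-1} - D_{j}) = C - (C-1)D_{n}\leqslant C.
\end{equation*}
Hence $\|\W\|^{2}\leqslant C$. Define $\V$ in the same way from the $R_{i}$ and $V_{i}$, so that $\|\V\|^{2}\leqslant C$. The map $x\mapsto\V^{*}\sigma(x)\W$ is normal with completely bounded norm at most $C$. It remains to compute it on $\A$.

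\emph{Step 3: the computation.} For $\xi\in H_{i}$ and $\eta\in\F_{i}$ we have
\begin{equation}\label{eq:recursion}
\W(\xi\otimes\eta) = S_{i}^{*}\xi\otimes\W\eta + W_{i}\xi\otimes\eta, \qquad \V(\xi\otimes\eta) = R_{i}^{*}\xi\otimes\V\eta + V_{i}\xi\otimes\eta.
\end{equation}
For $\xi\in H_{i}^{\circ}$ this is the definition. For $\xi\in L^{2}(B)$ it holds because $S_{i}^{*}$ and $R_{i}^{*}$ fix $\xi$, while $W_{i}$ and $V_{i}$ kill it. Consequently, for $a\in M_{i}$,
\begin{equation*}
\V^{*}\sigma(a)\W(\xi\otimes\eta) = R_{i}aS_{i}^{*}\xi\otimes\V^{*}\W\eta + V_{i}^{*}\pi_{i}(a)W_{i}\xi\otimes\eta.
\end{equation*}
Taking $a = 1$ and using $T_{i}(1) = 1$, we get $\V^{*}\W = 1$ by induction on the length of tensors. The same formula then gives $\V^{*}\sigma(a)\W = T_{i}(a)$.

Set $N_{i} = \ker\V^{*}\cap\KK_{i}^{\perp}$. We make two observations.
\begin{enumerate}
\item For $a\in M_{i}$, the range of $\sigma(a)\W - \W T_{i}(a)$ lies in $N_{i}$. We have just seen that it lies in $\ker\V^{*}$. By \eqref{eq:recursion}, the component of this operator in $\KK_{i} = L^{2}(B)\otimes\KK_{i}$ is $(eaS_{i}^{*} - eT_{i}(a))\otimes\W$, which vanishes by \eqref{eq:dilatable}.
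\item For $a\in M_{i}^{\circ}$ and $j\neq i$, we have $\sigma(a)N_{j}\subset N_{i}$. Indeed, if $\zeta\in N_{j}\subset\KK_{i}$, then $\sigma(a)\zeta = a\Omega\otimes\zeta$ is orthogonal to $\KK_{i}$, and $\V^{*}(a\Omega\otimes\zeta) = R_{i}a\Omega\otimes\V^{*}\zeta = 0$.
\end{enumerate}
Let $a_{1}\cdots a_{n}$ be a reduced word and set $y = T_{i_{2}}(a_{2})\cdots T_{i_{n}}(a_{n})$. Then
\begin{equation*}
\sigma(a_{1}\cdots a_{n})\W - \W T_{i_{1}}(a_{1})y = \sigma(a_{1})\big[\sigma(a_{2}\cdots a_{n})\W - \W y\big] + \big[\sigma(a_{1})\W - \W T_{i_{1}}(a_{1})\big]y.
\end{equation*}
By induction on $n$, this operator has its range in $N_{i_{1}}$. Applying $\V^{*}$ gives the required formula. By normality, the map takes its values in $M$.
\end{proof}

As a first use, we recover the truncation by word length of \cite{RX}. The argument is the one of \cite{PS} and \cite{BP} for trees.

\begin{cor}\label{cor:truncation}
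Let $0 < r < 1$ and let $\Phi_{r, d}$ be the map on $\A$ which fixes $B$ and multiplies reduced words of length $n$ by $r^{n}$ if $n\leqslant d$, and by $0$ otherwise. Then $\Phi_{r, d}$ extends normally to $\ast_{B}M_{i}$ and $\limsup_{d}\|\Phi_{r, d}\|_{cb}\leqslant 1$.
\end{cor}

\begin{proof}
Let $P_{n}$ be the projection of $\A$ onto the words of length $n$. By Example \ref{ex:radial} and Proposition \ref{prop:freeproduct}, $\|\sum_{n}w^{n}P_{n}\|_{cb}\leqslant\vert 1-w\vert/(1-\vert w\vert)$. Cauchy's formula on a circle of radius $s\in(r, 1)$ gives $\|P_{n}\|_{cb}\leqslant s^{-n}(1+s)/(1-s)$. Thus $\Phi_{r, d}$ converges in completely bounded norm to the complete contraction $\sum_{n}r^{n}P_{n}$. It extends normally because $\Phi_{r, d}^{(2)}$ is a contraction.
\end{proof}

\subsection{Averaging over scales}

We now construct dilatable maps, starting from the following data.

\begin{de}
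A \emph{$C$-approximating net} for a pair $(M, \E)$ is a net $(T_{t})$ of hermitian regular maps of finite rank such that $\|T_{t}\|_{cb}\leqslant C$, $\|T_{t}^{(2)}\|\leqslant C$ and $T_{t}^{(2)}\to 1$ $*$-strongly.
\end{de}

The first tool is a gliding hump argument, which turns weak convergence into convergence in completely bounded norm.

\begin{lem}\label{lem:hump}
Let $H_{0}$ be a finite-dimensional Hilbert space. Let $\theta_{t} : M\to\B(H_{0}, H)$ be a net of normal finite-rank maps such that $\|\theta_{t}\|_{cb}\leqslant L$ and $\theta_{t}(x)\to 0$ in the weak operator topology for every $x$. Then there are convex combinations of the $\theta_{t}$ with arbitrarily small completely bounded norm.
\end{lem}

\begin{proof}
Let $p$ be a finite-rank projection on $H$. The finitely many matrix entries of $p\theta_{t}(\cdot)$ tend weakly to $0$ in $M_{*}$. By Mazur's theorem, there are convex combinations $\theta$ with $\|p\theta(\cdot)\|_{cb}$ arbitrarily small. Given $N$, we can therefore choose inductively convex combinations $\theta^{1}, \dots, \theta^{N}$ and finite-rank projections $0 = p_{0}\leqslant\dots\leqslant p_{N}$ such that $\|p_{k-1}\theta^{k}(\cdot)\|_{cb}\leqslant 1/N$ and $p_{k}\theta^{k}(\cdot) = \theta^{k}$. The projections $p_{k} - p_{k-1}$ are mutually orthogonal, so that $\|\sum_{k}(p_{k} - p_{k-1})\theta^{k}(\cdot)\|_{cb}\leqslant L\sqrt{N}$. The average of the $\theta^{k}$ thus has completely bounded norm at most $1/N + L/\sqrt{N}$.
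\end{proof}

For a hermitian regular map $T$ with $R = T^{(2)}$, we define a hermitian map $\partial T : M\to\B(H)$ by
\begin{equation*}
\partial T(x) = T(x) - RxR^{*}.
\end{equation*}
For $b\in B$ we have $\partial T(x)b\Omega = T(xb)\Omega - Rxb\Omega = 0$. Hence $\partial T(x)e = e\,\partial T(x) = 0$. The next lemma gives an approximate version of this for any finite-rank projection.

\begin{lem}\label{lem:scale}
Let $(T_{t})$ be a $C$-approximating net, let $p\in\B(H)$ be a finite-rank projection and let $\epsilon > 0$. Then some convex combination $T$ of the $T_{t}$ satisfies, with $R = T^{(2)}$,
\begin{equation*}
\|(R-1)p\|\leqslant\epsilon, \qquad \|p(R-1)\|\leqslant\epsilon, \qquad \|p\,\partial T(\cdot)\|_{cb} = \|\partial T(\cdot)p\|_{cb}\leqslant\epsilon.
\end{equation*}
\end{lem}

\begin{proof}
After passing to a tail of the net, the first two norms are at most $\epsilon/2C$ for every convex combination. Apply Lemma \ref{lem:hump} with $H_{0} = pH$ and $\theta_{t}(x) = (T_{t}(x) - T_{t}^{(2)}x)p$. We get a convex combination $T$ such that $x\mapsto(T(x) - Rx)p$ has completely bounded norm at most $\epsilon/2$. Since $\partial T(x)p = (T(x) - Rx)p + Rx(1 - R^{*})p$, the last estimate follows. The two completely bounded norms are equal because $\partial T$ is hermitian.
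\end{proof}

We come to the central step of the paper.

\begin{prop}\label{prop:averaging}
Let $(T_{t})$ be a $C$-approximating net for $(M, \E)$ and let $C' > C$. Then there is a net of $C'$-dilatable maps $T$, each a convex combination of $\E$ and of the $T_{t}$, such that $T^{(2)}\to 1$ strongly.
\end{prop}

\begin{proof}
Fix a finite-rank projection $p_{0}\geqslant e$ and $0 < \delta < 1$. Choose $N$ so large that $\eta = 5C^{2}/N$ satisfies $\eta < \delta$ and $C(\delta + \eta)/(\delta - \eta)\leqslant C'$. We construct convex combinations $T_{1}, \dots, T_{N}$, with $R_{k} = T_{k}^{(2)}$, and finite-rank projections $p_{0}\leqslant p_{1}\leqslant\dots\leqslant p_{N}$ by induction. The map $T_{k}$ is given by Lemma \ref{lem:scale} for $p = p_{k-1}$ and $\epsilon = 1/N$, and $p_{k}$ is then chosen so that $R_{k} = p_{k}R_{k}p_{k}$. For $k\geqslant 1$ set
\begin{equation*}
f_{k} = 1 - p_{k-1}, \qquad q_{k} = p_{k} - p_{k-1}, \qquad \lambda_{k} = (1-\delta)/N,
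\end{equation*}
and set $T_{0} = \E$, $R_{0} = e$, $f_{0} = 1-e$, $\lambda_{0} = \delta$. Let
\begin{equation*}
T = \sum_{k=0}^{N}\lambda_{k}T_{k} \quad\text{and}\quad R = T^{(2)} = \sum_{k=0}^{N}\lambda_{k}R_{k}.
\end{equation*}
Then $\|(R-1)p_{0}\|\leqslant\delta + 1/N\leqslant 2\delta$. It is enough to prove that $T$ is $C'$-dilatable. Indeed, $R$ is then a contraction, so that it converges strongly to $1$ as $p_{0}\to 1$ and $\delta\to 0$.

We first decompose $\partial T$. Expanding the products gives
\begin{equation*}
\partial T(x) = \sum_{k=0}^{N}\lambda_{k}\partial T_{k}(x) + \sum_{k=0}^{N}\lambda_{k}(R_{k} - R)x(R_{k} - R)^{*}.
\end{equation*}
We have $\partial T_{0}(x) = f_{0}T_{0}(x)f_{0}$. For $k\geqslant 1$, the map $\partial T_{k}$ is within $2/N$, in completely bounded norm, of
\begin{equation*}
x\mapsto f_{k}\partial T_{k}(x)f_{k} = f_{k}T_{k}(x)f_{k} - q_{k}R_{k}xR_{k}^{*}q_{k}.
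\end{equation*}
The $q_{k}$ are mutually orthogonal, so that $x\mapsto\sum_{k\geqslant 1}\lambda_{k}q_{k}R_{k}xR_{k}^{*}q_{k}$ has completely bounded norm at most $C^{2}/N$. Therefore
\begin{equation}\label{eq:decomposition}
\partial T(x) = \sum_{k=0}^{N}\lambda_{k}f_{k}T_{k}(x)f_{k} + \sum_{k=0}^{N}\lambda_{k}(R_{k} - R)x(R_{k} - R)^{*} + Z(x),
\end{equation}
where $Z$ is normal and $\|Z\|_{cb}\leqslant(2 + C^{2})/N\leqslant\eta$. Every other term of \eqref{eq:decomposition} is annihilated by $e$ on both sides, hence $Z(x) = f_{0}Z(x)f_{0}$. The maps $T_{k}$, $\Id$ and $Z/\eta$ have completely bounded norm at most $C$. Lemma \ref{lem:sum} thus gives $\partial T(x) = V^{*}\pi(x)W$ with $V^{*}V, W^{*}W\leqslant CY$, where
\begin{align*}
Y & = \sum_{k=0}^{N}\lambda_{k}f_{k} + \sum_{k=0}^{N}\lambda_{k}(R_{k} - R)(R_{k} - R)^{*} + \eta f_{0} \\
& = \sum_{k=0}^{N}\lambda_{k}(f_{k} + R_{k}R_{k}^{*}) - RR^{*} + \eta f_{0}.
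\end{align*}

We now compare $Y$ with $1 - RR^{*}$. For $k\geqslant 1$, the operator $A_{k} = p_{k-1} + q_{k}R_{k}q_{k}$ has norm at most $C$, and
\begin{equation*}
R_{k} - A_{k} = (R_{k} - 1)p_{k-1} + p_{k-1}(R_{k} - 1)q_{k}
\end{equation*}
has norm at most $2/N$. Hence
\begin{equation*}
f_{k} + R_{k}R_{k}^{*}\leqslant f_{k} + A_{k}A_{k}^{*} + 4C/N\leqslant 1 + C^{2}q_{k} + 4C/N.
\end{equation*}
Since $f_{0} + R_{0}R_{0}^{*} = 1$ and $\sum_{k\geqslant 1}\lambda_{k}q_{k}\leqslant 1/N$, we get $\sum_{k}\lambda_{k}(f_{k} + R_{k}R_{k}^{*})\leqslant 1 + \eta$. This self-adjoint sum acts as the identity on $eH$, so it is in fact dominated by $1 + \eta f_{0}$. Using the first expression of $Y$ for a lower bound and the second for an upper bound, we obtain
\begin{equation*}
(\delta + \eta)f_{0}\leqslant Y\leqslant 1 - RR^{*} + 2\eta f_{0}.
\end{equation*}
It follows that $(\delta - \eta)f_{0}\leqslant 1 - RR^{*}$, and then that
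\begin{equation*}
CY\leqslant C\frac{\delta + \eta}{\delta - \eta}(1 - RR^{*})\leqslant C'(1 - RR^{*}).
\end{equation*}
Thus $T$ is $C'$-dilatable, with $S = R$.
\end{proof}

The results of this section combine as follows.

\begin{prop}\label{prop:assembly}
Let $(M_{i}, \E_{i})_{i\in I}$ be pairs, each with a $C$-approximating net, and let $C' > C$. Then there is a net of normal finite-rank maps $\Theta$ on $\ast_{B}M_{i}$ such that $\|\Theta\|_{cb}\leqslant C'$ and $\Theta^{(2)}\to 1$ strongly. Each $\Theta$ is the identity on $B$ and is given on reduced words by
\begin{equation}\label{eq:theta}
\Theta(a_{1}\cdots a_{n}) = c_{n}T_{i_{1}}(a_{1})\cdots T_{i_{n}}(a_{n}),
\end{equation}
where the $c_{n}$ are scalars and $T_{i}$ is a convex combination of $\E_{i}$ and of maps of the $i$-th net.
\end{prop}

\begin{proof}
Fix $C < C'' < C'$ and a finite subset $J\subset I$. For $i\in J$, let $T_{i}$ be a member of the net of $C''$-dilatable maps given by Proposition \ref{prop:averaging}. For $i\notin J$, let $T_{i} = \E_{i}$. Set $\Theta = (\ast_{i}T_{i})\circ\Phi_{r, d}$. Given $r$, Proposition \ref{prop:freeproduct} and Corollary \ref{cor:truncation} show that $\|\Theta\|_{cb}\leqslant C'$ for all large $d$.

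The range of $\Theta$ lies in the span of $B$ and of the products of at most $d$ elements of the spaces $T_{i}(M_{i})$, $i\in J$. This span is finite-dimensional. Moreover, $\Theta^{(2)}$ is a contraction, which acts on tensors of length $n\leqslant d$ by $r^{n}T_{i_{1}}^{(2)}\otimes\dots\otimes T_{i_{n}}^{(2)}$. It converges strongly to $1$ when $J$ increases to $I$, the $T_{i}$ run through their nets, $r\to 1$ and $d\to\infty$.
\end{proof}

\section{Permanence results}\label{sec:permanence}

What is left is to produce approximating nets. We do this first for quantum groups, where the maps have to be multipliers, and then for von Neumann algebras, where the difficulty is to bound $T^{(2)}$.

\subsection{Amalgamated free products of quantum groups}

As in \cite{F15}, we average multipliers over the finite subgroup. The version below gives maps which are at the same time multipliers and bimodular.

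\begin{lem}\label{lem:quantum}
Let $\h{\HH}$ be a finite quantum subgroup of $\h{\G}$, let $B = \Pol(\HH)$ and let $C > \Lambda_{cb}(\h{\G})$. Then $(L^{\infty}(\G), \E)$ has a $C$-approximating net consisting of multipliers.
\end{lem}

\begin{proof}
Let $z\in B$ be the support projection of the counit, so that $bz = zb = \varepsilon_{\G}(b)z$ for $b\in B$ and $\varepsilon_{\G}(z) = 1$. Since $\tau$ is a trace, the elements $\sqrt{\dim\alpha}\,u^{\alpha}_{kl}$ with $\alpha\in\Ir(\HH)$ form an orthonormal basis of $L^{2}(B)$. From $\tau((u^{\alpha}_{kl})^{*}z) = \delta_{kl}\tau(z)$ we get
\begin{equation*}
z = \tau(z)\sum_{\alpha\in\Ir(\HH)}\sum_{k}\dim(\alpha)u^{\alpha}_{kk}.
\end{equation*}
Applying $\varepsilon_{\G}$ shows that this is a convex combination of the $u^{\alpha}_{kk}$.

Fix $\Lambda_{cb}(\h{\G}) < C_{0} < C$ and let $\mathcal{S}$ be the convex set of functionals $\w$ such that $m_{\w}$ has finite rank and $\|m_{\w}\|_{cb}\leqslant C_{0}$. Setting $\w^{\dagger}(x) = \overline{\w(x^{*})}$, we have $m_{\w^{\dagger}}(x) = m_{\w}(x^{*})^{*}$, so that $\mathcal{S}$ is stable under $\w\mapsto\w^{\dagger}$. For a unitary representation $u$, unitarity gives
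\begin{equation*}
m_{\w(\cdot\,u_{kk})}(x) = \sum_{l}m_{\w}(xu_{kl})u_{kl}^{*}.
\end{equation*}
The row $(u_{kl})_{l}$ has norm one, so that $\mathcal{S}$ is stable under $\w\mapsto\w(\cdot\,u_{kk})$. By convexity it is stable under $\w\mapsto\w(\cdot\,z)$ and, using $\dagger$, under $\w\mapsto\w(z\,\cdot)$.

Take $\w_{t}\in\mathcal{S}$ converging pointwise to $\varepsilon_{\G}$. Replacing it by $(\w_{t} + \w_{t}^{\dagger})/2$, we can assume that $\w_{t} = \w_{t}^{\dagger}$. Since $\w_{t}(z)\to 1$, for large $t$ we can set
\begin{equation*}
\w'_{t}(x) = \w_{t}(zxz)/\w_{t}(z) \quad\text{and}\quad T_{t} = m_{\w'_{t}}.
\end{equation*}
These multipliers are hermitian, have finite rank, converge pointwise to the identity and eventually satisfy $\|T_{t}\|_{cb}\leqslant C$. We have $\w'_{t}(1) = 1$ and $\w'_{t}(bxb') = \varepsilon_{\G}(b)\w'_{t}(x)\varepsilon_{\G}(b')$ for $b, b'\in B$, so that $T_{t}$ is unital and $B$-bimodular. It also preserves $\Pol(\G)^{\circ}$, hence $\E\circ T_{t} = \E$.

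To bound $T_{t}^{(2)}$, let $x\in\Pol(\G)$ and write $\D(x) = \sum_{j}x_{j}\otimes y_{j}$ with $h(y_{j}^{*}y_{l}) = \delta_{jl}$. The invariance of $h$ and \eqref{eq:multiplier} give
\begin{equation*}
\sum_{j}x_{j}^{*}x_{j} = \|x\Omega\|^{2}\,1 \quad\text{and}\quad \sum_{j}T_{t}(x_{j})^{*}T_{t}(x_{j}) = \|T_{t}(x)\Omega\|^{2}\,1.
\end{equation*}
Thus $\|T_{t}^{(2)}\|\leqslant\|T_{t}\|_{cb}\leqslant C$, and $T_{t}$ extends to a regular map. Finally, $T_{t}^{(2)}$ is block diagonal with respect to the finite-dimensional coefficient spaces, so that it converges $*$-strongly to $1$.
\end{proof}

\begin{thm}\label{thm:quantum}
Let $(\h{\G}_{i})_{i\in I}$ be any family of discrete quantum groups with a common finite quantum subgroup $\h{\HH}$. Then
\begin{equation*}
\Lambda_{cb}(\ast_{\h{\HH}}\h{\G}_{i}) = \sup_{i\in I}\Lambda_{cb}(\h{\G}_{i}).
\end{equation*}
\end{thm}

\begin{proof}
Each $\h{\G}_{i}$ is a quantum subgroup of $\h{\G} = \ast_{\h{\HH}}\h{\G}_{i}$, which gives one inequality. For the other, let $C' > C > \sup_{i}\Lambda_{cb}(\h{\G}_{i})$ and apply Proposition \ref{prop:assembly} to the nets of Lemma \ref{lem:quantum}. The maps $T_{i}$ in \eqref{eq:theta} are multipliers, because $\E_{i}$ is one.

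Let $x = a_{1}\cdots a_{n}$ be a reduced word with $a_{j}\in\Pol(\G_{i_{j}})^{\circ}$. By \eqref{eq:coalgebra}, $\D(x)$ is a sum of elementary tensors whose first legs are reduced words with the same indices as $x$. Hence
\begin{equation*}
(\Theta\otimes\Id)\D(x) = c_{n}\prod_{j=1}^{n}(T_{i_{j}}\otimes\Id)\D(a_{j}) = c_{n}\prod_{j=1}^{n}\D(T_{i_{j}}(a_{j})) = \D(\Theta(x)).
\end{equation*}
Such words span $\Pol(\G)$ together with $B$, so that $\Theta$ is a multiplier by \eqref{eq:multiplier}. These multipliers have finite rank and completely bounded norm at most $C'$. They converge to the identity on each coefficient space because $\Theta^{(2)}\to 1$ strongly. Thus $\Lambda_{cb}(\h{\G})\leqslant C'$.
\end{proof}

\subsection{Amalgamated free products of von Neumann algebras}

We will use the Radon-Nikodym theorem of S. Sakai \cite[Thm 1.24.3]{S}: if $\varphi\leqslant\rho$ are normal positive functionals on a von Neumann algebra, then it contains an element $0\leqslant c\leqslant 1$ such that $\varphi = \rho(c\,\cdot\,c)$.

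\begin{lem}\label{lem:vonneumann}
Let $(M, \E)$ be a pair and let $C > \Lambda_{cb}(M)$. Then $(M, \E)$ has a $C$-approximating net.
\end{lem}

\begin{proof}
Fix $\Lambda_{cb}(M) < C_{0} < C_{1} < C$ and normal finite-rank maps $U_{t}$ converging point-weak-$*$ to the identity with $\|U_{t}\|_{cb}\leqslant C_{0}$. Replace $U_{t}$ by $x\mapsto\vert\U\vert^{-2}\sum_{u, v\in\U}u^{*}U_{t}(uxv^{*})v$, take hermitian parts, and pass to convex combinations. We can thus assume that the $U_{t}$ are $B$-bimodular and hermitian, and that $U_{t}(x)\to x$ strongly for every $x$.

\emph{Step 1: unital maps.} The self-adjoint element $y_{t} = U_{t}(1)$ commutes with $B$. Let $\eta = C_{1} - C_{0}$ and let $s_{t}$ be the spectral projection of $y_{t}$ for $[1-\eta, 1+\eta]$. Since $1 - s_{t}\leqslant\eta^{-2}(1 - y_{t})^{2}$, we have $s_{t}\to 1$ strongly. The maps
\begin{equation*}
x\mapsto\big[s_{t}U_{t}(x)s_{t} + \E(x)(1 - s_{t})\big] + \E(x)s_{t}(1 - y_{t})
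\end{equation*}
are unital, hermitian, $B$-bimodular, of finite rank, and converge strongly to the identity. The bracket is block diagonal, so their completely bounded norm is at most $C_{0} + \eta = C_{1}$. We rename them $U_{t}$.

\emph{Step 2: the $L^{2}$-bound.} Fix a finite-rank projection $p\in\B(H)$ and $0 < \epsilon < 1$. Apply Lemma \ref{lem:hump}, with $H_{0} = \C$, to the net $x\mapsto U_{t}(x)\Omega - qx\Omega$, indexed by $t$ and by the finite-rank projections $q\geqslant p$. We get a convex combination $U$ of the $U_{t}$ and an operator $p\leqslant P\leqslant 1$ such that
\begin{equation*}
\theta(x) = U(x)\Omega - Px\Omega
\end{equation*}
satisfies $\|\theta\|_{cb}\leqslant\epsilon\vert\U\vert^{-1/2}$. The factorization of $\theta$ gives a normal state $\psi_{0}$ such that $\|\theta(x)\|^{2}\leqslant\epsilon^{2}\vert\U\vert^{-1}\psi_{0}(x^{*}x)$. Let $F(x) = \vert\U\vert^{-1}\sum_{u\in\U}uxu^{*}$, which is a normal conditional expectation onto $B'\cap M$, and let $\psi = \psi_{0}\circ F$. Since $F(y)\geqslant y/\vert\U\vert$ for $y\geqslant 0$,
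\begin{equation}\label{eq:psi}
\|\theta(x)\|^{2}\leqslant\epsilon^{2}\psi(x^{*}x).
\end{equation}

Apply Sakai's theorem in $B'\cap M$ to $\varphi\leqslant\rho = \varphi + \epsilon\psi$. Both functionals are $F$-invariant, so the resulting $c\in B'\cap M$ satisfies $\varphi = \rho(c\,\cdot\,c)$ on all of $M$. In other words,
\begin{equation}\label{eq:sakai}
\|xc\Omega\|^{2} + \epsilon\psi(cx^{*}xc) = \|x\Omega\|^{2}.
\end{equation}
Moreover $\varphi(1 - c^{2})\leqslant\rho(1 - c^{2}) = \epsilon$, so that $\|(1-c)\Omega\|\leqslant\|(1 - c^{2})\Omega\|\leqslant\sqrt{\epsilon}$. Set
\begin{equation*}
U'(x) = U\big(cxc + \E(x)(1 - c^{2})\big).
\end{equation*}
This is $U$ composed with a normal, unital, completely positive and $B$-bimodular map. Hence $U'$ is normal, unital, hermitian, $B$-bimodular, of finite rank, and $\|U'\|_{cb}\leqslant C_{1}$. We have
\begin{equation*}
U'(x)\Omega - Pcxc\Omega = \theta(cxc) + \E(x)\big(\theta(1 - c^{2}) + P(1 - c^{2})\Omega\big).
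\end{equation*}
Let $\mu$ be a constant such that $\|b\|\leqslant\mu\|b\Omega\|$ for all $b\in B$. By \eqref{eq:psi} and \eqref{eq:sakai}, the right-hand side has norm at most $(1 + 2\mu)\sqrt{\epsilon}\|x\Omega\|$, while $\|Pcxc\Omega\|\leqslant\|x\Omega\|$. Thus $R' = U'^{(2)}$ has norm at most $1 + (1 + 2\mu)\sqrt{\epsilon}$.

Now let $p\to 1$ and $\epsilon\to 0$. Then $P\to 1$ strongly, and $c\to 1$ strongly because $\Omega$ is separating. Hence $R'\to 1$ strongly. Since $\limsup\|R'\|\leqslant 1$, we also have $R'^{*}\to 1$ strongly.

\emph{Step 3: the conditional expectation.} As $e$ has finite rank, $\|e(R'-1)\|\to 0$. Therefore $\|\E\circ U' - \E\|\leqslant\mu\|e(R'-1)\|\to 0$. This also holds in completely bounded norm, because the maps take their values in $B$. The maps $T = U' - \E\circ U' + \E$ are regular, hermitian and of finite rank, with $T^{(2)} = R' - e(R'-1)$. A tail of this net is $C$-approximating.
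\end{proof}

\begin{thm}\label{thm:vonneumann}
Let $(M_{i})_{i\in I}$ be von Neumann algebras with faithful normal conditional expectations onto a common finite-dimensional subalgebra $B$. Then
\begin{equation*}
\Lambda_{cb}(\ast_{B}M_{i}) = \sup_{i\in I}\Lambda_{cb}(M_{i}).
\end{equation*}
\end{thm}

\begin{proof}
Composing approximating maps with $\E_{M_{i}}$ gives $\Lambda_{cb}(M_{i})\leqslant\Lambda_{cb}(\ast_{B}M_{i})$. The converse inequality follows from Lemma \ref{lem:vonneumann} and Proposition \ref{prop:assembly}.
\end{proof}

\begin{rem}
Normality is essential in Lemma \ref{lem:hump}. Our method therefore does not settle the question of \cite{RX} for reduced free products of arbitrary C*-algebras.
\end{rem}

\subsection{Applications}

Let $\h{\HH}$ be a quantum subgroup of $\h{\G}$ and let $\theta : \Pol(\HH)\to\Pol(\G)$ be an injective morphism of Hopf $*$-algebras. The \emph{HNN extension} $\h{\LL}$ of P. Fima \cite{Fi} is obtained by adjoining to $\Pol(\G)$ a unitary $v$ such that $\D(v) = v\otimes v$ and $vbv^{*} = \theta(b)$ for $b\in\Pol(\HH)$.

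\begin{cor}\label{cor:hnn}
If $\h{\HH}$ is finite, then $\Lambda_{cb}(\h{\LL}) = \Lambda_{cb}(\h{\G})$.
\end{cor}

\begin{proof}
Let $\Pol(\K)$ be the universal $*$-algebra generated by copies $\iota_{n}(\Pol(\G))$, $n\in\Z$, with the relations $\iota_{n+1}(b) = \iota_{n}(\theta(b))$. The quantum group $\h{\K}$ is an increasing union of iterated free products of copies of $\h{\G}$ over finite quantum subgroups. By Theorem \ref{thm:quantum}, $\Lambda_{cb}(\h{\K}) = \Lambda_{cb}(\h{\G})$. The shift $\beta$ is a Hopf $*$-automorphism of $\Pol(\K)$, and the universal properties give $\Pol(\LL) = \Pol(\K)\rtimes_{\beta}\Z$, with $\iota_{n}(x) = v^{n}xv^{-n}$. In particular, $\h{\K}$ is a quantum subgroup of $\h{\LL}$, with conditional expectation $\E_{\K}(xv^{n}) = \delta_{n, 0}x$.

It remains to show that $\Lambda_{cb}(\h{\LL})\leqslant\Lambda_{cb}(\h{\K})$, which is the usual F{\o}lner argument (compare \cite{SS}). Let $m$ be a finite-rank multiplier of $\h{\K}$, let $d\geqslant 1$ and set
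\begin{equation*}
\widetilde{m}(y) = \frac{1}{d}\sum_{j, l=1}^{d}v^{j}m\big(\E_{\K}(v^{-j}yv^{l})\big)v^{-l}.
\end{equation*}
This is $m\otimes\Id_{M_{d}(\C)}$ composed on both sides with unital completely positive maps, so that $\|\widetilde{m}\|_{cb}\leqslant\|m\|_{cb}$. For $x\in\Pol(\K)$,
\begin{equation*}
\widetilde{m}(xv^{n}) = \frac{1}{d}\sum_{j - l = n}(\beta^{j}\circ m\circ\beta^{-j})(x)v^{n}.
\end{equation*}
Each $\beta^{j}\circ m\circ\beta^{-j}$ is a multiplier, so $\widetilde{m}$ is a finite-rank multiplier by \eqref{eq:multiplier}. It converges pointwise to the identity when $m\to\Id$ and then $d\to\infty$.
\end{proof}

The last result was obtained by P. Fima and A. Freslon in \cite{FF} for unimodular quantum groups with $\Lambda_{cb} = 1$. We refer to that paper for the definition of the fundamental quantum group.

\begin{cor}
Let $\h{\G}$ be the fundamental quantum group of a graph of discrete quantum groups with vertex groups $\h{\G}_{q}$ and finite edge groups. Then $\Lambda_{cb}(\h{\G}) = \sup_{q}\Lambda_{cb}(\h{\G}_{q})$. In particular, if a discrete group acts on a tree without inversion and with finite edge stabilizers, then its Cowling-Haagerup constant is the supremum of those of the vertex stabilizers.
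\end{cor}

\begin{proof}
For a finite graph, $\h{\G}$ is obtained by taking one amalgamated free product for each edge of a maximal subtree, and then one HNN extension for each remaining edge. Theorem \ref{thm:quantum} and Corollary \ref{cor:hnn} apply at every step. In general, $\h{\G}$ is an increasing union of such quantum groups. The last assertion follows by Bass-Serre theory.
\end{proof}

\begin{ex}
Let $\Gamma$ be a lattice in $Sp(n, 1)$ with $n\geqslant 2$. By \cite{CH}, $\Lambda_{cb}(\Gamma\times\Gamma) = (2n-1)^{2}$. Hence $(\Gamma\times\Gamma)\ast\Z$ is weakly amenable with constant exactly $(2n-1)^{2}$, and so is the free product of infinitely many copies of $\Gamma\times\Gamma$.
\end{ex}

\begin{rem}
The only hypothesis left in Theorem \ref{thm:quantum} is the finiteness of $\h{\HH}$, and it cannot be weakened to amenability. As observed in \cite{F15}, the group $\Z^{2}\rtimes SL(2, \Z)$ is an amalgamated free product of two virtually abelian groups and is not weakly amenable.
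\end{rem}

\end{document}
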